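\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\trf}{\mathrm{trf}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}
\title[Separable equivalence and abelian $p$-groups]{Separable equivalence determines abelian $p$-groups for odd $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of odd characteristic $p$, let $P$ be a finite abelian $p$-group and let $Q$ be an arbitrary finite $p$-group. We prove that $kP$ and $kQ$ are separably equivalent only if $Q\cong P$. Hence, in odd characteristic, having an abelian defect group of a given type is an invariant of blocks under separable equivalence. We first deduce from separable equivalence that certain traces do not vanish. Then we restrict the bimodules involved to a generic shifted cyclic subgroup, where they split into branches with horizontal traces. The cyclotomic Frobenius on topological Hochschild homology shows that a nondegenerate branch exists. This branch singles out a self-centralizing subgroup of $Q$ isomorphic to $P$, which is finally shown to be the whole of $Q$.
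\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A finite dimensional algebra $A$ \emph{separably divides} an algebra $B$ if $A$ is a direct summand of $M\otimes_BN$, for bimodules ${}_AM_B$ and ${}_BN_A$ which are finitely generated and projective on each side. Two algebras dividing one another are \emph{separably equivalent}. Linckelmann \cite{Lin11} observed that every block of a finite group algebra is separably equivalent to the group algebra of its defect group. This leads to the question, going back to him and studied by Peacock \cite{Pea17}, of whether a finite $p$-group $P$ is determined by the separable equivalence class of $kP$ in characteristic $p$. It contains the blockwise modular isomorphism problem of Navarro and Sambale \cite{NS18}, which asks whether Morita equivalent blocks have isomorphic defect groups.

Separable equivalence preserves complexity, whence the rank of $P$, and representation type \cite{Lin11,Pea17}. Peacock used the latter to tell some small cyclic groups apart. For the finer relation of Morita equivalence, Bessenrodt \cite{Bes89} recovered the type of a defect group which is known to be abelian, and it is shown in \cite{NS18} that the algebra $kG$ determines whether $G$ has abelian Sylow $p$-subgroups. For $p=2$ the general question has a negative answer, since non-isomorphic $2$-groups can have isomorphic group algebras \cite{GMR22}.

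In this paper we answer the question for odd $p$ whenever \emph{one} of the two groups is abelian. Explicitly, Theorem \ref{thm:main} states that, if $P$ is abelian and $kQ$ is separably equivalent to $kP$, then $Q\cong P$. Nothing is assumed on $Q$, and the main point is to prove that it is abelian. This cannot follow from an invariance of commutativity: a twisted group algebra of $P\rtimes E$, with $E$ a $p'$-group, is separably equivalent to $kP$ and can have a noncommutative local basic algebra. The consequences for blocks are drawn in Corollary \ref{cor:blocks}. We do not settle the case $p=2$, nor the case of two nonabelian groups.

Separable division is related to the theory of semiseparable functors of Ardizzoni and Bottegoni \cite{AB22}. Their Rafael-type Theorem reads semiseparability off the counit of an adjunction, and their associated idempotent measures how far the functor is from being separable. In Proposition \ref{prop:trace} we express this idempotent as a Hattori--Stallings trace. Over a local algebra it must be $1$, so that semiseparability, like separable division, implies that certain traces do not vanish.

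Next we localize these traces. The restriction of a bimodule to a generic shifted cyclic subgroup splits into components, and those of rank prime to $p$ define algebraic maps that we call \emph{branches}. Proposition \ref{prop:comp} describes their behaviour under composition. The key observation is Lemma \ref{lem:flat}: traces on a component are killed by all derivations of the parameter field. We deduce in Proposition \ref{prop:shape} that a branch with nonzero Jacobian bounds the invariants of its source by those of its target, and that it rules out central commutators in the source. To produce such a branch we iterate the cyclotomic Frobenius of Nikolaus and Scholze \cite{NS}, using the description of truncated polynomial algebras by Hesselholt and Madsen \cite{HM97} in the form given by Speirs \cite{Spe20}. Finally, Proposition \ref{prop:normalizer} controls normalizers. Its proof is modelled on the use of compatible ideals in Frobenius splitting and of Jacobian test elements in the work of Hochster and Huneke.

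Section \ref{sec:semisep} passes from functors to traces, Section \ref{sec:mult} introduces local multiplicities and Section \ref{sec:branches} studies branches. Section \ref{sec:thh} contains the only use of homotopy theory. The main theorem and its applications are in Section \ref{sec:main}.

\subsection*{Preliminaries and notations}
The prime $p$ is odd. Since separable equivalence survives extension of scalars, we take $k$ algebraically closed of characteristic $p$. Groups are finite $p$-groups unless otherwise stated. Bimodules are finite dimensional and projective on each side, and a $(G,H)$-bimodule is a $(kG,kH)$-bimodule. We write $\widehat G=\sum_{g\in G}g$, we denote by $J$ the radical of a group algebra, and $\Tr_B$ is the Hattori--Stallings trace. An endomorphism is called \emph{primary} if it is the sum of a scalar and a nilpotent endomorphism.

If $G$ is abelian, with a basis $g_1,g_2,\dots$ of orders $n_1,n_2,\dots$, we set $x_l=g_l-1$. Then $kG=\bigotimes_lk[x_l]/(x_l^{n_l})$ and $\widehat G=\prod_lx_l^{n_l-1}$. The elements $e_l=g_l^{n_l/p}$ form a basis of $\Omega(G)=\{g\mid g^p=1\}$, and $e_l-1=x_l^{n_l/p}$. The letter $P$ always denotes an abelian group of rank $r\geq1$. When it acts on the right, we write $B=kP$ and use $m_j,y_j$ in place of $n_l,x_l$.

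\section{Semiseparable functors and traces}\label{sec:semisep}
In Subsection \ref{sub:idemp} we compute the idempotent of a semiseparable functor between module categories of symmetric algebras. Subsection \ref{sub:groupalg} extracts what is needed for group algebras.

\subsection{The associated idempotent}\label{sub:idemp}
A functor is \emph{semiseparable} if the natural transformation it induces on hom-sets is von Neumann regular. It then has an associated idempotent natural endomorphism of the identity functor \cite[Proposition 1.4]{AB22}. A functor with left adjoint $\mathcal F$ and counit $\epsilon$ is semiseparable if and only if $\epsilon\mathcal F\circ\gamma\mathcal F=\mathrm{Id}$ for some natural transformation $\gamma$, and in this case the idempotent is $\epsilon\circ\gamma$ \cite[Theorem 2.1, Lemma 2.2, Remark 2.3]{AB22}.

Let $A$ and $A'$ be symmetric algebras with symmetrizing forms $\delta$ and $\delta'$. For an endomorphism $\varphi$ of an $(A,A')$-bimodule $M$, define $z_M(\varphi)\in Z(A)$ by
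\begin{equation}\label{eq:z}
\delta(a\,z_M(\varphi))=\delta'(\Tr_{A'}(a\varphi))\qquad\text{for all }a\in A.
\end{equation}

\begin{prop}\label{prop:trace}
The functor $\Hom_A(M,-)$ is semiseparable if and only if $z_M(\varphi)$ acts as the identity on $M$ for some $\varphi$. This element is then the associated idempotent. If $A$ is local and $M\neq0$, the following are equivalent.
\begin{enumerate}[$(1)$]
\item $\Hom_A(M,-)$ is semiseparable.
\item $z_M(\varphi)=1$ for some $\varphi$.
\item $A$ is a direct summand of $M\otimes_{A'}N$ for some bimodule $N$.
\end{enumerate}
\end{prop}
\begin{proof}
The two forms identify $\Hom_A(M,A)$ with $\Hom_{A'}(M,A')$, and so $M\otimes_{A'}\Hom_A(M,A)$ with $\End_{A'}(M)$. The counit is induced by the bimodule map $\epsilon:\End_{A'}(M)\to A$ such that $\delta(a\epsilon(f))=\delta'(\Tr_{A'}(af))$. A natural transformation $\gamma$ in the other direction is a bimodule map $A\to\End_{A'}(M)$, that is, an endomorphism $\varphi$ of the bimodule $M$. Since $\epsilon\circ\gamma=z_M(\varphi)$, the first two assertions follow from the results just recalled.

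A nonzero idempotent of a local algebra is $1$, whence $(1)\Leftrightarrow(2)$. Condition $(2)$ says that $\epsilon$ splits, which gives $(3)$. By adjunction every bimodule map $M\otimes_{A'}N\to A$ factors through $\epsilon$, so $(3)$ gives $(2)$.
\end{proof}

\subsection{Group algebras}\label{sub:groupalg}
On a group algebra we take for $\delta$ the coefficient of the identity element.

\begin{cor}\label{cor:data}
Assume that $kP$ and $kQ$ are separably equivalent. Then there are a $(P,Q)$-bimodule $N$ and a $(Q,P)$-bimodule $M$, with primary endomorphisms $\psi$ and $\varphi$, such that
\begin{enumerate}[$(1)$]
\item $\Tr_B(\widehat G\varphi)\neq0$ for every subgroup $G$ of $Q$;
\item $\Tr_B(\widehat P(\psi\otimes\varphi))\neq0$ on $N\otimes_{kQ}M$.
\end{enumerate}
\end{cor}
\begin{proof}
By Proposition \ref{prop:trace} we can achieve $z_N(\psi)=1$ and $z_M(\varphi)=1$. Traces are additive over direct summands and the centres are local. So, after passing to summands and multiplying by central units, we may take $N$ and $M$ indecomposable. Then $\psi$ and $\varphi$ are primary. By \eqref{eq:z}, $\delta(\Tr_B(a\varphi))=\delta(a)$ for all $a\in kQ$, which gives $(1)$. Applying this to a representative $a$ of $\Tr_{kQ}(\widehat P\psi)$, we get $\delta(\Tr_B(\widehat P(\psi\otimes\varphi)))=\delta(\Tr_{kQ}(\widehat P\psi))=1$.
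\end{proof}

\section{Local multiplicities}\label{sec:mult}
Subsection \ref{sub:points} recalls support varieties in the form we need and defines multiplicities. These are shown to be invariant under deformation in Subsection \ref{sub:deform}, and their behaviour under tensor products is the subject of Subsection \ref{sub:comp}.

\subsection{Points and components}\label{sub:points}
Let $K\supseteq k$ be an algebraically closed field and $E$ an elementary abelian group with basis $e_1,e_2,\dots$. For $\lambda=\sum\lambda_le_l\in E_K:=E\otimes_{\FF_p}K$ set $u_\lambda=\sum\lambda_l(e_l-1)$. Modulo $J^2$ this element is independent of the basis. Let $T=K[u]/(u^p)$ and let $t$ be the standard generator of $H^2(T,K)$. The pullback of $f\in H^{2d}(E,k)$ along $u\mapsto u_\lambda$ is $f(\lambda)t^d$, where $f(\lambda)$ is a polynomial in the $\lambda_l^p$. We denote by $s_j\in H^2(P,k)$ the class, inflated from the $j$-th cyclic factor, with $s_j(\sigma)=\sigma_j^p$ for $\sigma\in\Omega(P)_K=K^r$.

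Write $H(G)$ for the even cohomology ring of $G$. By Quillen's theorem \cite{Qui71}, every $k$-algebra map $H(G)\to K$ has the form $f\mapsto f(\mu)$ with $\mu\in E_K$ and $E\leq G$. If $E$ is taken minimal, the pair $(E,\mu)$ is unique up to conjugation. We call $\mu$ a \emph{point} of $G$ and $E$ its \emph{carrier}.

An \emph{operator over $G$} is a pair $(L,u)$, where $L$ is a free right $KG$-module of finite rank and $u$ is an endomorphism with $u^p=0$. We regard it as an object of the stable category of $T\otimes KG$. The morphisms that are stably trivial have the form
\[
\sum_{i=0}^{p-1}u^i\theta u^{p-1-i}=\ad_u^{p-1}(\theta),\qquad \theta\ \ KG\text{-linear}.
\]
Thus stably trivial endomorphisms have trace zero. The class $t$ acts invertibly on $L$, so each $f\in H^{2d}(G,k)$ defines a natural stable endomorphism $f/t^d$. Up to a projective summand, $L$ is therefore a direct sum of \emph{components} $L_\mu$, on which every $f/t^d-f(\mu)$ is stably nilpotent. All morphisms between different components are stably trivial. If $(L,u)$ is defined over a separably closed field, the components can be chosen over that field.

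\begin{defn}
The point $\mu$ \emph{occurs} in $(L,u)$ if $L_\mu$ is not projective. Its \emph{multiplicity} $\mult(L,u;\mu)\in\FF_p$ is the rank of $L_\mu$ over $KG$, taken modulo $p$.
\end{defn}

Stably nilpotent endomorphisms of a $T$-module have trace zero. Hence, for $V=L\otimes_{KG}K$,
\begin{equation}\label{eq:trace}
\tr\bigl(f/t^d\,\big|\,V\bigr)=\sum_\mu\mult(L,u;\mu)\,f(\mu).
\end{equation}
By linear independence of characters, these traces determine the multiplicities.

We use the following results of Carlson \cite{Car83} and of Avrunin and Scott \cite{AS82}.
\begin{itemize}
\item A point $\mu$ occurs in $(L,u)$ if and only if $L$ is not free over $K[v]/(v^p)$, where $v$ acts as $u-u_\mu$. In particular, the points occurring in a restriction of $L$ are the preimages of those occurring in $L$.
\item For an elementary abelian group, freeness of a module over $v\in J\setminus J^2$ depends only on $v$ modulo $J^2$.
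\item For a $(G,G')$-bimodule $M$, the set $Y_M$ of pairs $(\lambda,\mu)$ such that $\mu$ occurs in $(M,u_\lambda)$ is the variety of the annihilator of $\Ext^*(M,M)$ in $H(G)\otimes H(G')$. As $M$ is projective on each side, both projections of $Y_M$ are finite.
\end{itemize}

\subsection{Behaviour under deformation}\label{sub:deform}
\begin{lem}\label{lem:poly}
Let $V$ be a finite dimensional module over $R=K[z_1,\dots,z_n]/(z_1^p,\dots,z_n^p)$ and let $f\in\Ext_R^{2d}(V,V)$, with $d\geq1$. The trace of $f/t^d$ on the restriction of $V$ along $u\mapsto\sum\lambda_lz_l$ is a form of degree $d$ in the $\lambda_l^p$.
\end{lem}
\begin{proof}
Declare $u$ and the $z_l$ primitive, so that restriction is a tensor functor. It carries the categorical trace of $f$, which lies in $H^{2d}(R,K)$, to $t^d\,\tr(f/t^d)$. The pullback of any class in $H^{2d}(R,K)$ is $t^d$ times a form of the stated kind.
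\end{proof}

\begin{lem}\label{lem:homotopy}
Let $u,u'$ be commuting operators on a free $KG$-module $L$, with $u^p=u'^p=0$. Assume that the points occurring in $(L,u+\theta u')$, for $\theta\in K$, lie in a fixed finite set. Then their multiplicities are independent of $\theta$.

In particular, if $M$ is an $(E,G)$-bimodule with $E$ elementary abelian, the multiplicities of $(M,u)$ for $u\in J(KE)\setminus J(KE)^2$ depend only on $u$ modulo $J^2$.
\end{lem}
\begin{proof}
The left-hand side of \eqref{eq:trace} is polynomial in $\theta$ by Lemma \ref{lem:poly}. The right-hand side takes finitely many values. So both are constant. For $u'\in J^2$, the occurring points do not depend on $\theta$.
\end{proof}

\subsection{Behaviour under composition}\label{sub:comp}
\begin{prop}\label{prop:comp}
Let $(L,u)$ be an operator over $Q$, let $M$ be a $(Q,P)$-bimodule and assume $\mult(L\otimes_{kQ}M,u;\sigma)\neq0$. Then there is a point $\mu$ of $Q$, with carrier $E$, such that for $C=C_Q(E)$ we have
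\[
\mult(L|_C,u;\mu)\neq0\qquad\text{and}\qquad\mult(M,u_\mu;\sigma)\neq0 .
\]
\end{prop}
\begin{proof}
By additivity, $\sigma$ has nonzero multiplicity in $L_\mu\otimes_{kQ}M$ for some $\mu$. Let $L'$ be the $\mu$-component of $L|_C$.

First we check that the natural map $L'\otimes_{KC}KQ\to L_\mu$ is a stable isomorphism; this is the argument of \cite{Ben95}. The stabilizer of $\mu$ in $Q$ is $C$, and $E$ is central in $C$. By Mackey's formula, the $\mu$-component of $(L'\otimes_{KC}KQ)|_C$ is then $L'$, so the map is a stable isomorphism on the $\mu$-components of the restrictions to $C$. Hence $\mu$ does not occur in its cone. No other point does, so the cone is projective. We get $\mult(L'\otimes_{kC}M,u;\sigma)\neq0$.

The element $u_\mu$ is central in $KC$, so it acts on $L'$ and commutes with $u$. Set $u^\theta=(1-\theta)u+\theta u_\mu$. Let $\mu'\in E'_K$, where $E\leq E'\leq C$ is elementary abelian with a basis extending that of $E$. For $\theta\neq1$,
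\[
u^\theta-u_{\mu'}=(1-\theta)(u-u_{\mu''}),\qquad\mu''=\frac{\mu'-\theta\mu}{1-\theta},
\]
while $u^1-u_{\mu'}=u_{\mu-\mu'}$. In both cases $L'$ is free over this element unless $\mu'=\mu$. So $\mu$ is the only point that can occur in $(L',u^\theta)$.

Homogeneous elements of $H(C)\otimes H(P)$ vanishing on $Y_M$ act nilpotently on $M$, and hence on $L'\otimes_{kC}M$. Thus every point $\sigma'$ occurring in $(L'\otimes_{kC}M,u^\theta)$ satisfies $(\mu,\sigma')\in Y_M$, and Lemma \ref{lem:homotopy} applies. At $\theta=1$ this operator is a direct sum of $\operatorname{rank}_{KC}L'$ copies of $(M,u_\mu)$. Therefore
\[
\mult(L'\otimes_{kC}M,u;\sigma)=\mult(L|_C,u;\mu)\cdot\mult(M,u_\mu;\sigma).\qedhere
\]
\end{proof}

\section{Branches}\label{sec:branches}
We now let $\lambda$ be generic. Subsection \ref{sub:defbranch} defines branches, Subsection \ref{sub:localtr} proves that traces on them are horizontal, and Subsection \ref{sub:shape} derives the restrictions they impose on the groups.

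\subsection{Branches and their sum}\label{sub:defbranch}
Let $E$ be elementary abelian of rank $r$. Let $F$ be a separable closure of $k(\lambda_1,\dots,\lambda_r)$, with the derivations $\partial_l=\partial/\partial\lambda_l$. Their common kernel is $F^p$. A \emph{branch} of an $(E,G)$-bimodule $M$ is a point of $G$ with nonzero multiplicity in $(M\otimes\overline F,u_\lambda)$. By Lemma \ref{lem:homotopy}, the branches do not depend on the basis of $E$. The branches of a bimodule whose left group is abelian of rank $r$ are those of its restriction to $\Omega$ of that group.

\begin{lem}\label{lem:separable}
If $\mu$ is a branch, then $f(\mu)\in F^p$ for all $f\in H(G)$.
\end{lem}
\begin{proof}
By \eqref{eq:trace} and Lemma \ref{lem:poly}, $\sum_{\mu'}\mult(\mu')f(\mu')\in F^p$ for all $f\in H(G)\otimes F^p$. Choose $f_0\in H(G)\otimes\overline F$ equal to $1$ at $\mu$ and to $0$ at the other branches. As $\overline F/F^p$ is purely inseparable, $f_0^q\in H(G)\otimes F^p$ for a large power $q$ of $p$. Now apply the first sentence to $f_0^qf$.
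\end{proof}

For $G=P$, a branch is thus a vector $\sigma\in F^r$. We call it \emph{nondegenerate} if $\det(\partial_l\sigma_j)\neq0$. For a polynomial $h$ in $r$ variables over $k$, set
\[
\Theta(h)=\sum_\sigma\mult(\sigma)\,h(\sigma),
\]
the sum running over the branches. For a monomial $\sigma^b$, the element $\Theta(\sigma^b)^p$ is the trace of $s^b/t^{|b|}$ in \eqref{eq:trace}. By Lemma \ref{lem:poly}, $\Theta$ takes values in $k[\lambda]$, it preserves degrees, and
\begin{equation}\label{eq:special}
\Theta(h)(\lambda)=\sum_\sigma\mult(M,u_\lambda;\sigma)\,h(\sigma)\qquad\text{for every }\lambda\in E_k .
\end{equation}

\subsection{Local traces}\label{sub:localtr}
Fix a branch $\sigma$ of an $(E,P)$-bimodule $M$, of multiplicity $m$, and write $u=u_\lambda$. Let $\pi$ be the projection of $M\otimes F$ onto its $\sigma$-component $L$. For an endomorphism $a$ of the $(E,P)$-bimodule $M$, set
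\[
\tau(a)=\Tr_B(a\pi)\in B\otimes F,
\]
and extend $\tau$ by $F$-linearity. Denote by $\tau_j(a)\in F$ the coefficient of $y_j^{m_j/p}$ in $\tau(a)$.

\begin{lem}\label{lem:flat}
For endomorphisms $a,b$ of the $(E,P)$-bimodule $M$, the following hold.
\begin{enumerate}[$(1)$]
\item $\tau(ab)=\tau(ba)$ and $\tau(a^p)=\tau(a)^p$.
\item $\tau(a)\in B\otimes F^p$.
\item If $a$ is unipotent, then $\tau_j(ua)=m\sigma_j$.
\end{enumerate}
\end{lem}
\begin{proof}
$(1)$. The maps $\pi a(1-\pi)$ and $(1-\pi)a\pi$ are stably trivial. Hence $a\mapsto\pi a\pi$ is multiplicative up to stably trivial maps, which have trace zero. Both identities hold for traces of matrices over the commutative ring $B\otimes F$.

$(2)$. Fix $l$ and put $z=e_l-1=\partial_lu$. Differentiating $\pi^2=\pi$ shows that $\partial_l\pi=X+X'$, where $X=\pi(\partial_l\pi)(1-\pi)$ and $X'=(1-\pi)(\partial_l\pi)\pi$. Differentiating $[u,\pi]=0$ gives $\ad_u(X)=\pi z(1-\pi)$. This is a morphism into $L$ from its complement, so it equals $\ad_u^{p-1}(\theta)$ for a $B$-linear map $\theta$ between the same summands. Then $X-\ad_u^{p-2}(\theta)$ is another such morphism, so it also lies in the image of $\ad_u^{p-1}$. Since $p\geq3$, we conclude that $X$ lies in the image of $\ad_u$. The same holds for $X'$. As $a$ commutes with $u$, we obtain $\partial_l\tau(a)=\Tr_B(a\,\partial_l\pi)=0$.

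$(3)$. Set the variables other than $y=y_j$ equal to zero, and write $n=m_j$. Lift the matrices of $u$ and $\pi a\pi$ on $L$ to matrices $U$ and $A$ over $F[y]$. Then $U^p=y^nS$ and $AU-UA=y^nS'$ for some matrices $S,S'$. The class $s_j$ is that of the square-zero extension $F[y]/(y^{2n})\to F[y]/(y^n)$, and it acts as the obstruction to lifting. So $S$ induces the stable endomorphism $s_j/t$ of $V=L\otimes_Bk$.

Passing from $(UA)^p$ to $U^pA^p$ takes $\binom p2$ transpositions. Each of them changes the coefficient of $y^n$ in the trace by the same amount, namely $\tr(S'U^{p-1}A^{p-1}\,|\,V)$. Since $p$ divides $\binom p2$, the coefficient of $y^n$ in $\tr((UA)^p)$ is $\tr(SA^p\,|\,V)$. This equals $m\sigma_j^p$, because $SA^p-\sigma_j^p$ is stably nilpotent on $V$. On the other hand $\tr((UA)^p)=\tr(UA)^p$, and here the coefficient of $y^n$ is $\tau_j(ua)^p$.
\end{proof}

\subsection{The shape of a branch}\label{sub:shape}
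\begin{prop}\label{prop:shape}
Let $E$ be a central elementary abelian subgroup of rank $r$ of a group $C$, containing all the elements of order $p$. Let $M$ be a $(C,P)$-bimodule and let $\sigma$ be a branch of its restriction to $E$.
\begin{enumerate}[$(1)$]
\item If $\sigma$ is nondegenerate, then $C$ is abelian.
\item If $C$ is abelian, with invariants $n_1,\dots,n_r$, then
\[
\sigma_j=\sum_l\lambda_lc_{lj},\qquad\text{where }c_{lj}\in F^{n_l}\text{ and }c_{lj}=0\text{ if }n_l>m_j .
\]
In particular, if $\sigma$ is nondegenerate, then $C$ embeds in $P$.
\end{enumerate}
\end{prop}
\begin{proof}
Each $g\in C$ is a unipotent endomorphism of the $(E,P)$-bimodule $M$. By Lemma \ref{lem:flat},
\begin{equation}\label{eq:linear}
m\sigma_j=\sum_l\lambda_l\,\tau_j((e_l-1)g),\qquad m\,\partial_l\sigma_j=\tau_j((e_l-1)g).
\end{equation}

$(1)$. Suppose $C$ is not abelian. Choose a noncentral element $g$ of its second centre with $g^p$ central. Then $g$ is conjugate to $zg$ for some central $z$ of order $p$, and we may take $e_1=z$. By Lemma \ref{lem:flat}(1), $\tau((e_1-1)g)=0$. So $\partial_1\sigma=0$ by \eqref{eq:linear}, a contradiction.

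$(2)$. Take $g=1$ in \eqref{eq:linear}. We have $\tau(e_l-1)=\tau(x_l)^{n_l/p}$ with $\tau(x_l)\in B\otimes F^p$. Thus the coefficients of $\tau(e_l-1)$ lie in $F^{n_l}$, and only monomials whose exponents are divisible by $n_l/p$ appear. This gives the formula. Since $c_{lj}=\partial_l\sigma_j$, a nonzero term of $\det(c_{lj})$ provides a permutation $\varpi$ with $n_l\leq m_{\varpi(l)}$ for all $l$.
\end{proof}

\section{The cyclotomic Frobenius}\label{sec:thh}
It remains to connect the traces of Corollary \ref{cor:data} with branches. Subsection \ref{sub:weights} states the known facts we use. In Subsection \ref{sub:propagate} a nonzero trace is propagated to higher Hochschild homology, and Subsection \ref{sub:conseq} interprets the outcome.

\subsection{Weights}\label{sub:weights}
For a $k$-algebra $R$, let $\HH(R)=\THH(R)\otimes_{\THH(k)}k$ be the Hochschild complex with its circle action. Let $\Phi$ be the composite
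\[
\THH(R)\longrightarrow\THH(R)^{tC_p}\longrightarrow\HH(R)^{tC_p},
\]
whose first map is the cyclotomic Frobenius. The ring $\Lambda=\pi_*(k^{tC_p})$ is one dimensional in each degree. Its nonzero homogeneous elements of even degree are units, and its odd part is generated by an element $\vartheta$ with $\vartheta^2=0$.

\begin{enumerate}[(T1)]
\item The map $\Phi$ is compatible with external products. A $k$-algebra map from $R$ to the endomorphism ring of a finite free $R'$-module induces transfers $\trf$ from $R$ to $R'$, on $\THH$ and on $\HH$. They are compatible with $\Phi$. On $\HH$ the transfer is $k$-linear and equivariant, and it is induced by the usual trace map. This is the functoriality of $\THH$ on $k$-linear categories, see \cite{NS} and \cite[Section 3]{AMN18}.

\item Let $R$ be a tensor product of algebras $k[x]/(x^n)$ and $k[\zeta]$, graded by the multidegree $w$, called weight. Then $\THH(R;w)\simeq\THH(k)\otimes Y(w)$ and $\HH(R;w)\simeq k\otimes Y(w)$, for finite complexes $Y(w)$ with circle action. The map $\Phi$ sends weight $w$ to weight $pw$, and it is the composite
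\[
\THH(k)\otimes Y(w)\longrightarrow k^{tC_p}\otimes Y(w)\simeq(k\otimes Y(pw))^{tC_p}.
\]
See \cite[Section 4]{Spe20}. The last equivalence is stated there with $\THH(k)$ in place of $k$; it holds because $Y(pw)$ is obtained from its $C_p$-fixed subcomplex $Y(w)$ by attaching finitely many free cells. Consequently, $\Phi$ \emph{sends a $\pi_*\THH(k)$-basis in weight $w$ to a $\Lambda$-basis in weight $pw$}.

\item If $p\mid n$, then $\HH_*(k[x]/(x^n))$ is the tensor product of $k[x]/(x^n)$, the exterior algebra on $dx$, and the divided power algebra on a class $\gamma_n$ of degree $2$ and weight $n$, see \cite[Section 7]{HM97} and \cite[Section 3]{Spe20}. In weight $w\geq1$, with $d=\lfloor w/n\rfloor$, it has a basis of two classes. One is $\gamma_w=x^{w-nd}\gamma_n^{[d]}$, of degree $2d$. The other has degree $2d+1$ if $n\nmid w$, and degree $2d-1$ if $n\mid w$. The same holds for $k[\zeta]$, with $d=0$ and degrees $0,1$.
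\end{enumerate}

For a multidegree $w$, we let $\gamma_w$ be the product of the classes in (T3). We let $\hat\gamma_w$ be its image under the non-equivariant map $k\otimes Y(w)\to\THH(k)\otimes Y(w)$.

Let $B^\infty=\bigotimes_jk[y_j^{1/p^\infty}]/(y_j^{m_j})$. Adjoining $p$-th roots preserves the classes $\gamma_w$ and kills the $dy_j$. So $\HH_*(B^\infty;w)$ is one dimensional, spanned by $\gamma_w$. Statement (T2) passes to $B^\infty$, apart from finiteness of $Y(w)$, because the Tate construction commutes with filtered colimits of uniformly bounded complexes.

\subsection{Propagation of a trace}\label{sub:propagate}
Let $G$ be abelian of rank $r$. Let $\varphi$ be an endomorphism of a $(G,P)$-bimodule $M$ with $\Tr_B(\widehat G\varphi)=\widehat P$. Make $R=kG[\zeta]$ act on $M$, with $\zeta$ acting as $\varphi$, and set
\[
w_i=p^i(n_1-1,\dots,n_r-1,1),\qquad w_i'=p^i(m_1-1,\dots,m_r-1).
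\]

\begin{lem}\label{lem:propagate}
If $\gamma_{w_j}$ and $\gamma_{w'_j}$ have the same degree for all $j\leq i$, then $\gamma_{w_i'}$ appears with nonzero coefficient in $\trf(\gamma_{w_i})\in\HH_*(B)$.
\end{lem}
\begin{proof}
Let $\chi_i:\HH(R;w_i)\to\HH(B^\infty;w_i')$ be the composite of the transfer, the map induced by $B\to B^\infty$, and the projection onto the weight $w'_i$. We show by induction that $\chi_i(\gamma_{w_i})\neq0$. For $i=0$ this is the hypothesis on $\varphi$. Assume it for $i$, and let $D$ be the common degree of $\gamma_{w_{i+1}}$ and $\gamma_{w'_{i+1}}$.

The image of $\hat\gamma_{w_i}$ in $\THH(B^\infty;w'_i)$ lies in the lowest homotopy group and is nonzero there, so it is a $\pi_*\THH(k)$-basis. By (T1) and (T2), $\chi_{i+1}^{tC_p}(\Phi\hat\gamma_{w_i})$ is a $\Lambda$-basis. In particular,
\begin{equation}\label{eq:nonzero}
\chi_{i+1}^{tC_p}(\vartheta\,\Phi\hat\gamma_{w_i})\neq0 .
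\end{equation}

Consider now one tensor factor of $R$. Let $w$ be the corresponding entry of $w_i$, let $X$ be the weight $pw$ part of the Hochschild complex of that factor, and let $2d$ be the degree of $\gamma_{pw}$. We claim that $\Phi\hat\gamma_w=\xi+\vartheta\eta$, where $\xi$ comes from $(\tau_{\geq2d}X)^{tC_p}$. This is clear if $X$ is $2d$-connective. Otherwise $X$ has homology in degrees $2d-1$ and $2d$. By (T2), $\pi_*X^{tC_p}$ has dimension two in each degree, so the long exact sequence of the truncation breaks into
\[
0\to\pi_*(\tau_{\geq2d}X)^{tC_p}\to\pi_*X^{tC_p}\to\Lambda\otimes\pi_{2d-1}X\to0 .
\]
As $\Phi\hat\gamma_w$ has even degree, its image on the right is divisible by $\vartheta$. This proves the claim.

Take the product over all the factors and use $\vartheta^2=0$. We find that $\vartheta\,\Phi\hat\gamma_{w_i}$ comes from an element of $\pi_*(\tau_{\geq D}\HH(R;w_{i+1}))^{tC_p}$ whose image in $\Lambda\otimes\HH_D(R;w_{i+1})$ is $\kappa\otimes\gamma_{w_{i+1}}$, for some $\kappa\in\Lambda$. The target of $\chi_{i+1}$ is concentrated in degree $D$. Hence the left-hand side of \eqref{eq:nonzero} equals $\kappa\,\chi_{i+1}(\gamma_{w_{i+1}})$, and $\chi_{i+1}(\gamma_{w_{i+1}})\neq0$.
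\end{proof}

\subsection{Two consequences}\label{sub:conseq}
If $\Tr_B(\widehat G\varphi)\neq0$, then multiplying $\varphi$ by a suitable element of $B$ makes this trace equal to $\widehat P$. A primary endomorphism remains primary in the process.

\begin{prop}\label{prop:degree2}
Let $C$ be a group whose centre $G$ has rank $r$. Let $\varphi$ be an endomorphism of a $(C,P)$-bimodule with $\Tr_B(\widehat G\varphi)\neq0$. Then there are $f_1,\dots,f_r\in H^2(C,k)$ such that $f_l(\mu)=\mu_l^p$ for $\mu\in\Omega(G)_K$.
\end{prop}
\begin{proof}
Restriction to the subgroups of order $p$ defines a linear map $H^2(C,\FF_p)\to\Hom(\Omega(G),\FF_p)$, and we must show that it is onto. If it is not, there is $z\in G$ of order $p$ for which $H_2(\langle z\rangle,k)\to H_2(C,k)$ is zero. As $z$ is central, the decomposition of Hochschild homology over conjugacy classes shows that $\HH_2(k\langle z\rangle)\to\HH_2(kC)$ is zero.

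Choose a basis of $G$ with $z=g_1^{n_1/p}$. The class $\gamma_{n_1}$ of the first factor comes from $\HH_2(k\langle z\rangle)$, so it vanishes in $\HH_*(kC[\zeta])$. Now $\gamma_{w_1}$ is divisible by $\gamma_{n_1}^{[p-1]}$, and hence by $\gamma_{n_1}$. The map $\HH_*(kG[\zeta])\to\HH_*(kC[\zeta])$ is $\HH_*(kG[\zeta])$-linear, so it kills $\gamma_{w_1}$. The transfer factors through this map, whence $\trf(\gamma_{w_1})=0$. But $\gamma_{w_1}$ and $\gamma_{w_1'}$ both have degree $2r(p-1)$, and Lemma \ref{lem:propagate} gives a contradiction.
\end{proof}

\begin{prop}\label{prop:coeff}
Let $G\cong P$, with $n_l=m_l$ for all $l$, and let $q$ be the exponent of $P$. Set $a=(q-q/n_l)_l$. Assume that a $(G,P)$-bimodule has a primary endomorphism $\varphi$ with $\Tr_B(\widehat G\varphi)\neq0$. Then $\lambda^a$ appears with nonzero coefficient in $\Theta(\sigma^a)$.
\end{prop}
\begin{proof}
Take $p^i\geq q$ so large that $\varphi^{p^i}$ is a scalar. Put $b=(p^i/q)a$ and $d=|b|$, so that $w'_i=nb:=(n_lb_l)_l$. Lemma \ref{lem:propagate} applies for all $i$. Since $\gamma_{w_i}=\zeta^{p^i}\gamma_{nb}$, it shows that $\gamma_{nb}$ appears in $\trf(\gamma_{nb})$.

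Pair $\HH_{2d}$ with $H^{2d}$ through the augmentation. Let $\alpha_\lambda:T\to KG$ send $u$ to $u_\lambda$, and let $\gamma\in\HH_{2d}(T)$ be the class of weight $pd$ with $t^d\cap\gamma=1$. On chains, for $f\in H^{2d}(P,k)$, one has
\[
\langle\trf(a_0\otimes\dots\otimes a_{2d}),f\rangle=\tr\bigl(a_0\,f_V(a_1,\dots,a_{2d})\bigr).
\]
Here the cocycle $f_V$, obtained by applying $f$ to matrix entries, represents the action of $f$ on $V=M\otimes_Bk$. Therefore
\[
\langle\trf(\alpha_{\lambda*}\gamma),s^b\rangle=\tr(s^b/t^d\,|\,V)=\Theta(\sigma^b)^p=\Theta(\sigma^a)^{p^{i+1}/q}.
\]
The coefficient of $\lambda^{pb}$ in $\alpha_{\lambda*}\gamma$ has degree $2d$ and weight $nb$. By (T3) it is a multiple of $\gamma_{nb}$. It pairs to $1$ with the class $s^b$ of $G$, because $\alpha_\lambda^*(s^b)=\lambda^{pb}t^d$. So this multiple is nonzero, and pairing with $s^b$ is a nonzero multiple of taking the coefficient of $\gamma_{nb}$. Hence $\lambda^{pb}$ appears in $\Theta(\sigma^a)^{p^{i+1}/q}$, as required.
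\end{proof}

\section{The main theorem and applications}\label{sec:main}
Subsection \ref{sub:sametype} analyses the situation of Proposition \ref{prop:coeff}. We prove the main theorem in Subsection \ref{sub:proof} and apply it to blocks in Subsection \ref{sub:blocks}.

\subsection{Bimodules between groups of the same type}\label{sub:sametype}
In this subsection $G\cong P$ has exponent $q=p^\ell$, and $M$ is a $(G,P)$-bimodule with a primary endomorphism $\varphi$ such that $\Tr_B(\widehat G\varphi)\neq0$. For $0\leq i<\ell$ set
\[
I_i=\{l\mid n_l\geq p^{\ell-i}\},\qquad D_i=(-1)^{|I_i|}\prod_{l\in I_i}\partial_l^{\,p-1}.
\]
Then $I_{\ell-1}=\{1,\dots,r\}$, and $a=\sum_ip^i(p-1)\mathbf 1_{I_i}$. For a branch $\sigma$, let $c_{lj}$ be as in Proposition \ref{prop:shape}(2) and put $\Delta_i=\det(c_{lj})_{l,j\in I_i}\in F^{p^{\ell-i}}$. Define $d_i(\sigma)\in F^{p^{\ell-i}}$ and $\Theta_i$ by
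\[
d_0(\sigma)=\mult(\sigma),\qquad d_{i+1}(\sigma)^p=d_i(\sigma)\Delta_i^{p-1},\qquad\Theta_i(h)=\sum_\sigma d_i(\sigma)h(\sigma).
\]
For a polynomial $h$, let $\mathsf Ch$ be the $p$-th root of $(-1)^r\prod_j(\partial/\partial\sigma_j)^{p-1}h$. This Cartier operator satisfies $\mathsf C(h'^ph)=h'\,\mathsf Ch$.

\begin{lem}\label{lem:theta}
For $0\leq i<\ell$ and every polynomial $h$,
\begin{equation}\label{eq:theta}
\Theta_{i+1}(h)^p=D_i\Theta_i\Bigl(h^p\prod_{j\in I_i}\sigma_j^{p-1}\Bigr),\qquad\Theta_\ell(\mathsf Ch)^p=D_{\ell-1}\Theta_{\ell-1}(h).
\end{equation}
All the $\Theta_i$ take values in $k[\lambda]$, and $\Theta_\ell(1)\in k^\times$. In particular, $M$ has a nondegenerate branch.
\end{lem}
\begin{proof}
For commuting elements $\xi_j$ with $\xi_j^p=0$, and a square matrix $c$, one has
\begin{equation}\label{eq:glynn}
\prod_l\Bigl(\sum_jc_{lj}\xi_j\Bigr)^{p-1}=\det(c)^{p-1}\prod_j\xi_j^{p-1}.
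\end{equation}
This identity is known from \cite{Gly98}; it says that the general linear group acts on the socle of $k[\xi]/(\xi_j^p)_j$ by $\det^{p-1}$. On polynomials in a branch, $\partial_l$ acts as $\sum_jc_{lj}\,\partial/\partial\sigma_j$. Moreover $\partial_l$ kills the $c_{l'j}$, and the $d_i(\sigma)$ with $i<\ell$. So \eqref{eq:glynn} gives \eqref{eq:theta}.

An element of $F$ whose $p$-th power lies in $k[\lambda]$ belongs to $k[\lambda]$. By induction, each $\Theta_i$ is polynomial valued and preserves degrees. The coefficient of $\lambda^{pb}$ in $D_if$ is that of $\lambda^{pb+(p-1)\mathbf 1_{I_i}}$ in $f$. Hence $\Theta_\ell(1)^q$ is the coefficient of $\lambda^a$ in $\Theta(\sigma^a)$, which is nonzero by Proposition \ref{prop:coeff}. So $d_\ell(\sigma)\neq0$ for some branch, and then $\Delta_{\ell-1}=\det(\partial_l\sigma_j)\neq0$.
\end{proof}

\begin{prop}\label{prop:normalizer}
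Assume that $M$ is the restriction of an $(H,P)$-bimodule, where $H$ is a $p$-group containing $G$ as a normal subgroup. Then $H$ centralizes $E=\Omega(G)$.
\end{prop}
\begin{proof}
Let $Z\subseteq E_k$ be the subspace fixed by $H$, and suppose that $\dim Z<r$. Conjugation by $g\in H$ sends $u_\lambda$ to $u_{g\lambda}$ modulo $J^2$. So, by \eqref{eq:special} and Lemma \ref{lem:homotopy}, the values of $\Theta_0=\Theta$ are $H$-invariant. The subgroup $E_i=\langle e_l\mid l\in I_i\rangle$ is characteristic in $G$, and $H$ acts on it with determinant $1$. By \eqref{eq:glynn}, $D_i$ commutes with $H$. Thus the values of all the $\Theta_i$ are $H$-invariant.

\emph{If an invariant polynomial $f$ vanishes on $Z$, then so does $D_if$.} Indeed, let $z\in Z$ and let $\varepsilon$ be a variable. The sum $\sum_{v\in E_i}f(z+\varepsilon v)$ is zero, because the fixed vectors $v$ contribute zero and the other orbits have size divisible by $p$. Now $\sum_{v\in E_i}v^b=0$ unless every entry of $b$ is a positive multiple of $p-1$. So the coefficient of $\varepsilon^{|I_i|(p-1)}$ in the first sum is $\pm(D_if)(z)$.

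Let $\mathcal S\subseteq k^r$ be the projection of $Y_M\cap(Z\times k^r)$. It is closed, of dimension at most $\dim Z$. Let $\mathfrak a$ be its radical ideal. By \eqref{eq:special}, $\Theta_0(\mathfrak a)$ vanishes on $Z$. By \eqref{eq:theta} and the previous paragraph, so do $\Theta_1(\mathfrak a),\dots,\Theta_{\ell-1}(\mathfrak a)$, and finally $\Theta_\ell(\mathfrak b)$, where $\mathfrak b$ is the ideal $\mathsf C(\mathfrak a)$.

The ideal $\mathfrak b$ does not vanish at a smooth point of $\mathcal S$. In fact, as $\dim\mathcal S<r$, there are polynomials $h_1,\dots,h_r$ forming local coordinates centred at such a point, with $h_1\in\mathfrak a$. By \eqref{eq:glynn}, $\mathsf C((h_1\cdots h_r)^{p-1})$ is nonzero there.

Extend $\Theta_\ell$ to $k[\lambda,\sigma]$ by $k[\lambda]$-linearity. It kills the ideal $I(Y_M)$, since the branches lie on $Y_M$. Hence it maps the ideal $\mathfrak d$ generated by $I(Y_M)$, $I(Z)$ and $\mathfrak b$ into $I(Z)$. The zero set of $\mathfrak d$ projects finitely into the singular locus of $\mathcal S$, so its dimension is less than $\dim Z$. Therefore $\mathfrak d$ contains some $f\in k[\lambda]$ which does not vanish on $Z$. But then $\Theta_\ell(f)=f\,\Theta_\ell(1)\notin I(Z)$ by Lemma \ref{lem:theta}, a contradiction.
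\end{proof}

\subsection{The main theorem}\label{sub:proof}
\begin{thm}\label{thm:main}
Let $k$ be a field of odd characteristic $p$, let $P$ be a finite abelian $p$-group and let $Q$ be a finite $p$-group. The following assertions are equivalent.
\begin{enumerate}[$(1)$]
\item $Q\cong P$.
\item $kP$ and $kQ$ are separably equivalent.
\item There are a nonzero $(P,Q)$-bimodule $N$ and a nonzero $(Q,P)$-bimodule $M$ such that $\Hom_{kP}(N,-)$ and $\Hom_{kQ}(M,-)$ are semiseparable.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly $(1)\Rightarrow(2)$, and $(2)\Leftrightarrow(3)$ is Proposition \ref{prop:trace}, whose proof works over any field. Assume $(2)$ and extend scalars to $\overline k$. Separable equivalence preserves complexity \cite[Theorem 1]{Pea17}, so $P$ and $Q$ have the same rank $r$. We may assume $r\geq1$. Take $N,M,\psi,\varphi$ as in Corollary \ref{cor:data}.

\emph{Step 1: the subgroup $C$.} The endomorphism $\psi\otimes\varphi$ is primary. By Lemma \ref{lem:theta}, the $(P,P)$-bimodule $N\otimes_{kQ}M$ has a nondegenerate branch $\sigma\in F^r$. Apply Proposition \ref{prop:comp} to $(N\otimes\overline F,u_\lambda)$. We get a point $\mu$ of $Q$, with carrier $E$ and $C=C_Q(E)$, such that $\mu$ is a branch of the $(P,C)$-bimodule $N$ and $\mult(M,u_\mu;\sigma)\neq0$.

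The coordinates of $\sigma$ are algebraically independent over $k$. They are algebraic over $k(\mu)$, because $(\mu,\sigma)\in Y_M$. Hence $E$ has rank $r$ and the coordinates of $\mu$ are algebraically independent. As $Q$ has rank $r$, every element of order $p$ in $C$ lies in $E$. In particular $E=\Omega(Z(C))$.

\emph{Step 2: both factors are nondegenerate.} By Corollary \ref{cor:data}(1), applied to $Z(C)$, Proposition \ref{prop:degree2} provides classes $f_l\in H^2(C,k)$ with $f_l(\mu)=\mu_l^p$. By Lemma \ref{lem:separable}, $\mu\in F^r$. Since $\mu$ is generic in $E_{\overline F}$, the point $\sigma$ is a branch of the $(E,P)$-bimodule $M$, with $\mu$ playing the role of $\lambda$. So its coordinates are separable over $k(\mu)$, and the chain rule gives
\[
0\neq\det\Bigl(\frac{\partial\sigma}{\partial\lambda}\Bigr)=\det\Bigl(\frac{\partial\mu}{\partial\lambda}\Bigr)\det\Bigl(\frac{\partial\sigma}{\partial\mu}\Bigr).
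\]

\emph{Step 3: $C\cong P$.} Apply Proposition \ref{prop:shape} to the nondegenerate branch $\sigma$ of $M$. It shows that $C$ is abelian and embeds in $P$. Now $N$ is a bimodule between the abelian groups $P$ and $C$ of rank $r$, with the nondegenerate branch $\mu$. By Proposition \ref{prop:shape}(2), $P$ embeds in $C$.

\emph{Step 4: $C=Q$.} By Corollary \ref{cor:data}(1), $\Tr_B(\widehat C\varphi)\neq0$. So Proposition \ref{prop:normalizer} applies with $G=C$ and $H=N_Q(C)$. It shows that $N_Q(C)$ centralizes $E$, that is, $N_Q(C)=C$. A proper subgroup of a finite $p$-group is never self-normalizing. Therefore $Q=C\cong P$.
\end{proof}

\subsection{Blocks}\label{sub:blocks}
\begin{cor}\label{cor:blocks}
Let $k$ be algebraically closed of odd characteristic $p$. Let $A$ and $A'$ be blocks of finite group algebras over $k$, with defect groups $P$ and $Q$, and assume that $P$ is abelian. Then $A$ and $A'$ are separably equivalent if and only if $Q\cong P$. In particular, $Q\cong P$ whenever $A$ and $A'$ are Morita equivalent, derived equivalent, or stably equivalent of Morita type.
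\end{cor}
\begin{proof}
Separable equivalence is transitive, and $A$ and $A'$ are separably equivalent to $kP$ and $kQ$ respectively \cite{Lin11}. So Theorem \ref{thm:main} gives the first assertion. A derived equivalence of blocks induces a stable equivalence of Morita type \cite{Ric91}. Under such an equivalence, either both blocks have trivial defect group, or the defining bimodules give a separable equivalence.
\end{proof}

Since a group algebra is separably equivalent to that of a Sylow subgroup \cite{Lin11}, we also get the following.

\begin{cor}
Let $p$ be odd and let $G$ be a finite group with an abelian Sylow $p$-subgroup $P$. For a finite group $H$, the algebras $kG$ and $kH$ are separably equivalent if and only if the Sylow $p$-subgroups of $H$ are isomorphic to $P$.
\end{cor}

\begin{rmk}
The assumption $p\neq2$ is essential to the proofs of Lemma \ref{lem:flat}, through $p-2\geq1$ and $p\mid\binom p2$, and of Lemma \ref{lem:propagate}, through $\vartheta^2=0$. We do not know whether Theorem \ref{thm:main} holds for $p=2$.
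\end{rmk}

\begin{thebibliography}{99}
\bibitem{AMN18} B. Antieau, A. Mathew, T. Nikolaus, \emph{On the Blumberg--Mandell K\"unneth theorem for TP}, arXiv:1710.05658.
\bibitem{AB22} A. Ardizzoni, L. Bottegoni, \emph{Semiseparable functors}, arXiv:2202.12113.
\bibitem{AS82} G. S. Avrunin, L. L. Scott, \emph{Quillen stratification for modules}, Invent. Math. 66 (1982).
\bibitem{Ben95} D. J. Benson, \emph{Cohomology of modules in the principal block of a finite group}, New York J. Math. 1 (1995).
\bibitem{Bes89} C. Bessenrodt, \emph{The isomorphism type of an abelian defect group of a block is determined by its modules}, J. London Math. Soc. 39 (1989).
\bibitem{Car83} J. F. Carlson, \emph{The varieties and the cohomology ring of a module}, J. Algebra 85 (1983).
\bibitem{GMR22} D. Garc\'ia-Lucas, L. Margolis, \'A. del R\'io, \emph{Non-isomorphic $2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. 783 (2022).
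\bibitem{Gly98} D. G. Glynn, \emph{The modular counterparts of Cayley's hyperdeterminants}, Bull. Austral. Math. Soc. 57 (1998).
\bibitem{HM97} L. Hesselholt, I. Madsen, \emph{On the $K$-theory of finite algebras over Witt vectors of perfect fields}, Topology 36 (1997).
\bibitem{Lin11} M. Linckelmann, \emph{Finite generation of Hochschild cohomology of Hecke algebras of finite classical type in characteristic zero}, Bull. London Math. Soc. 43 (2011).
\bibitem{NS18} G. Navarro, B. Sambale, \emph{On the blockwise modular isomorphism problem}, arXiv:1706.03476.
\bibitem{NS} T. Nikolaus, P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).
\bibitem{Pea17} S. F. Peacock, \emph{Separable equivalence, complexity and representation type}, arXiv:1705.11029.
\bibitem{Qui71} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. 94 (1971).
\bibitem{Ric91} J. Rickard, \emph{Derived equivalences as derived functors}, J. London Math. Soc. 43 (1991).
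\bibitem{Spe20} M. Speirs, \emph{On the $K$-theory of truncated polynomial algebras, revisited}, arXiv:1901.10602.
\end{thebibliography}
\end{document}
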